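\documentclass[11pt, a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ev}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
\Large\textbf{The Zaitsev Model Self-Organises to the\\ Depinning Threshold}
\end{center}
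\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1em}

\begin{abstract}
In Zaitsev's Robin Hood model, the site of a torus with the largest stress repeatedly hands a random amount of stress to its neighbours. This system has no control parameter, yet it is predicted to tune itself to the depinning threshold $f_c$ of an elastic interface in a random medium. We prove this in every dimension. In stationarity, avalanches above a level $f$ have bounded mean size if $f > f_c$, the mean size diverges as $f$ decreases to $f_c$, and it is exponentially large in the volume if $f < f_c$. We also show that $f_c$ is both the critical point of the associated closed sandpile and, up to sign, the stationary density of the open one, so the density conjecture holds for this sandpile in all dimensions. The proofs combine a statistical tilt symmetry with the Aleksandrov maximum principle and with metric entropy bounds.
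\end{abstract}

\section{Introduction}

This article concerns the long-run behaviour of a lattice system in which only the highest ranked site is updated. Let $d \geq 1$ and $L \geq 3$, let $\T = (\Z/L\Z)^d$ be the torus with $N = L^d$ sites, and write
\[
    \Delta u(x) = \frac{1}{2d} \sum_{y \sim x} \bigl(u(y) - u(x)\bigr)
\]
for the discrete Laplacian. The state of the Zaitsev model at time $t \in \{0, 1, \dots\}$ is a stress field $h_t \colon \T \to \R$, which evolves by
\begin{equation} \label{eq:model}
    h_{t + 1} = h_t + U_t \, \Delta \one_{\{x_t\}}, \qquad x_t = \operatorname*{arg\,max}_{x \in \T} h_t(x),
\end{equation}
with ties broken according to a fixed order. In words, the site $x_t$ \emph{topples}: it loses the amount $U_t$, and each of its neighbours gains $U_t/(2d)$. The amounts $U_0, U_1, \dots$ are independent copies of a random variable $U$. We assume throughout that $U$ takes values in $(0, 1]$ and has a density bounded by a constant $\rho$. The usual choice is the uniform distribution. The total stress is conserved, and we normalise it to be zero.

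Zaitsev \cite{zaitsev} proposed the model \eqref{eq:model} as a description of creep at low temperature. Together with invasion percolation and the Bak--Sneppen model, it became one of the standard examples of self-organised criticality through extremal dynamics \cite{pmb}, and it has also been applied to dry friction \cite{bfz}. The central observable is the \emph{signal}
\[
    M_t = \max_{x \in \T} h_t(x) \geq 0.
\]
For a level $f$, the times at which $M_t \leq f$ cut the evolution into stretches called $f$-\emph{avalanches}. The size of an avalanche is the number of topplings in it. The scaling theory of Paczuski, Maslov \& Bak \cite{pmb} rests on the following picture: as $L \to \infty$, the stationary law of the signal develops a lower edge, the mean size of $f$-avalanches is finite above this edge and diverges as the edge is approached, and the edge is the depinning threshold of an interface driven by a constant force. Our aim is to prove these three assertions.

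The stationary distribution of \eqref{eq:model} is not known explicitly, and the selection of the maximum couples all sites to each other. We get around both difficulties by trading the rank-based rule for a family of barriers. If the stress is written as the Laplacian of a height function, then the dynamics can cross a surface with Laplacian at most $f$ only at a time when $M_t \leq f$. The problem is then to decide when such surfaces exist, and how often the dynamics is forced to cross them.

\subsection{The Depinning Threshold}

Let $S_x \subset \R$, for $x \in \Z^d$ or $x \in \T$, be independent two-sided stationary renewal processes whose gaps are distributed as $U$. We call $S = (S_x)_x$ the \emph{medium}. We put $Q_{\ell} = \{-\ell, \dots, \ell\}^d$. The \emph{interior} of the cube $z + Q_{\ell}$ is $z + Q_{\ell - 1}$, and its remaining sites form its \emph{boundary}. All sites of $\Z^d$ and of $\T$ count as interior.

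\begin{definition} \label{def:surface}
Let $V$ be $\Z^d$, $\T$, or a cube. A \emph{surface} on $V$ is a function $u \colon V \to \R$ with $u(x) \in S_x$ for all $x \in V$. It is $f$-\emph{stable} if $\Delta u \leq f$ in the interior of $V$.
\end{definition}

To topple a site $x$ of a surface $u$ is to replace $u(x)$ by the next point of $S_x$. The effect on the stress $\Delta u$ is the one in \eqref{eq:model}. The \emph{flat surface} consists of the smallest nonnegative point of each $S_x$. Start from the flat surface on $\Z^d$ and, in each round, topple all sites whose stress exceeds $f$. If there is a nonnegative $f$-stable surface, then this process comes to rest at the least such surface, which we denote by $u^f$. Otherwise, every site topples infinitely often (see Section \ref{sec:surfaces}).

\begin{definition} \label{def:fc}
The \emph{depinning threshold} is
\[
    f_c = \inf\bigl\{f \geq 0 \colon \pr(\text{there is a nonnegative $f$-stable surface on } \Z^d) > 0\bigr\}.
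\]
\end{definition}

This definition makes no reference to extremal dynamics. Our main result says that the extremal dynamics nevertheless finds $f_c$. We write $M$ for the maximum of a stress field. Unless we say otherwise, $c$ and $C$ denote positive constants that may change from line to line. They may depend on $d$, the law of $U$, and fixed parameters such as $f$, but never on $L$.

\begin{theorem} \label{thm:main}
For every $L \geq 3$, the Markov chain \eqref{eq:model} has a stationary distribution. Let $\pi_L$ be any choice of stationary distributions.
\begin{enumerate}[noitemsep, label = (\roman*)]
    \item \label{it:below} If $f < f_c$, then $\pi_L(M \leq f) \leq C e^{-c L^d}$.
    \item \label{it:above} If $f > f_c$, then $\liminf_{L \to \infty} \pi_L(M \leq f) > 0$.
    \item \label{it:edge} If $f \geq f_c$, then $\limsup_{L \to \infty} \pi_L(M \leq f) \leq (4d^2 + 1) \rho \, (f - f_c)$.
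\end{enumerate}
\end{theorem}

In stationarity, $f$-avalanches start at rate $\pi_L(M \leq f)$ per toppling, so their mean size is $1/\pi_L(M \leq f)$. By Theorem \ref{thm:main}, the mean size is exponentially large in the volume below $f_c$, remains bounded as $L \to \infty$ above $f_c$, and diverges at least as fast as $(f - f_c)^{-1}$ as $f \downarrow f_c$. The proof gives the same bounds for long-run time averages from any initial state.

\begin{remark}
We do not determine critical exponents beyond the bound in \ref{it:edge}, and we do not prove that $\pi_L$ converges as $L \to \infty$. Part \ref{it:above} controls the mean size of an avalanche. It does not imply that the avalanche containing a typical time has tight size, and we make no such claim.
\end{remark}

The threshold is nontrivial, as the following bounds show. For the uniform distribution they read $\frac{1}{4e} \leq f_c \leq \frac{1}{3}$.

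\begin{proposition} \label{prop:bounds}
In every dimension, $\dfrac{\ev[U]}{2e} \leq f_c \leq \dfrac{\ev[U^2]}{2\ev[U]}$.
\end{proposition}

\subsection{Connection with Closed and Open Sandpiles}

Toppling every site whose stress exceeds a fixed level turns the model into a stochastic sandpile with continuous mass. Dickman, Mu\~noz, Vespignani \& Zapperi \cite{dmvz} proposed that extremal dynamics and slow driving are two mechanisms which steer a system to the absorbing-state transition of its closed version. For slowly driven sandpiles, this prediction is known as the density conjecture.

Consider first the closed system on $\T$, started from the flat surface. Let $\tau_f \in [0, \infty]$ be the number of topplings performed until no stress exceeds $f$. This number does not depend on the order in which the sites with stress above $f$ are toppled. In particular, it is the first time at which the Zaitsev model, started from the same surface, has $M_t \leq f$.

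\begin{theorem} \label{thm:closed}
If $f > f_c$, then $\pr(\tau_f \leq C L^d) \to 1$ as $L \to \infty$, and on $\Z^d$ we have
\begin{equation} \label{eq:tail}
    \pr\bigl(u^f(0) > r\bigr) \leq C e^{-c r^{d/2}}, \qquad r \geq 0.
\end{equation}
If $f < f_c$, then $\pr(\tau_f \leq e^{c L^d}) \leq C e^{-c L^d}$.
\end{theorem}

It follows that, from the flat surface, the record $\min_{s \leq t} M_s$ converges to $f_c$ in probability whenever $L \to \infty$ and $t = t(L)$ satisfies $t/L^d \to \infty$ and $\log t = o(L^d)$. This record is called the gap in \cite{pmb}.

The open system lives on $\Lambda = Q_{L - 1}$. Here a site topples when its stress is positive, and stress sent out of $\Lambda$ is lost. We start from any deterministic stress field and add a deterministic sequence of nonnegative loads, at any sites, with infinite total. The system relaxes completely after each addition.

\begin{theorem} \label{thm:open}
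As the number of additions grows, the law of the stress field of the open system converges in total variation to a law $\mu_L$ that depends neither on the initial state nor on the loads. For every $\eps > 0$,
\[
    \mu_L\biggl(\Bigl\lvert \frac{1}{\lvert \Lambda\rvert} \sum_{x \in \Lambda} h(x) + f_c \Bigr\rvert > \eps\biggr) \leq C e^{-c L^d}.
\]
\end{theorem}

Thus the open system settles at a mean stress that lies $f_c$ below its toppling level. This is exactly the distance at which the closed system passes from rapid absorption to sustained activity.

\subsection{Reformulation via a Finite-Size Criterion}

All three theorems are derived from estimates on a single quantity. For $\eps > 0$ and an integer $\ell \geq 1$, set
\[
    p(f, \eps, \ell) = \pr\bigl(\text{there is an $f$-stable surface $u$ on $Q_{\ell}$ with } \lvert u\rvert \leq \eps \ell^2\bigr).
\]

\begin{definition} \label{def:fstar}
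We let $f_*$ be the infimum of all $f \geq 0$ such that $\limsup_{\ell \to \infty} p(f, \eps, \ell) = 1$ for every $\eps > 0$.
\end{definition}

The flat surface is $1$-stable, so $f_* \leq 1$. The definition supplies very little information: above $f_*$ there is no rate of convergence, and below $f_*$ the probability is merely bounded away from one. We shall upgrade both statements to bounds that are exponential in the volume, and show that $f_* = f_c$.

The natural strategy is to cut a large domain into cubes of side about $\ell$ and to use their independence. The obstacle is that a surface chooses its own height and slope in each cube, and may choose them so as to visit only exceptional parts of the medium. We therefore have to count the available choices. Above $f_*$, only the concave envelope of the surface matters, and concave functions have bounded entropy per cube. This suffices because a cube is exceptional with very small probability. Below $f_*$, that probability may be close to one, so we need an entropy per cube that is close to zero. We obtain it by showing that every function with bounded Laplacian is unusually smooth at one of finitely many scales.

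\subsection{Related Literature}

The physics of extremal dynamics, including the relation between the Zaitsev model and linear interface depinning, is developed in \cite{pmb}. On the mathematical side, Chayes, Chayes \& Newman \cite{ccn} related invasion percolation to the critical point of Bernoulli percolation, and Meester \& Znamenski \cite{mz} studied avalanche thresholds of the Bak--Sneppen model. In both models, the variables that lie on the inactive side of a given level remain independent. This property is lost in \eqref{eq:model}, where stress is conserved and accumulates. We are not aware of an earlier rigorous identification of the threshold of the Zaitsev model in any dimension.

For interfaces under a constant force, Dirr, Dondl \& Scheutzow \cite{dds} proved pinning at small forces by patching together local supersolutions, a device that we also use. Dondl \& Scheutzow \cite{ds} proved motion at large forces. The closest work to ours is that of Bodineau \& Teixeira \cite{bt}, who introduced a finite-size criterion and a renormalisation scheme for interface motion in random media, with the aim of approaching the transition itself. These articles do not treat extremal dynamics.

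The density conjecture is not a general fact. Fey, Levine \& Wilson \cite{flw} disproved it for the deterministic abelian sandpile on several graphs and gave numerical evidence against it on $\Z^2$. For activated random walk, it is part of the programme described by Levine \& Silvestri \cite{ls}, and Hoffman, Johnson \& Junge \cite{hjj} proved it in dimension one. Theorems \ref{thm:closed} and \ref{thm:open} concern a different sandpile, but hold in every dimension. The description of $\mu_L$ in Section \ref{sec:sandpiles} is analogous to the exact sampling result of Levine \& Liang \cite{ll}.

Several of our tools are borrowed. The monotonicity in Section \ref{sec:surfaces} is Middleton's no-passing rule \cite{middleton}, known for sandpiles as the least action principle \cite{flp}. The tilt symmetry is a staple of the physics of depinning \cite{nf}. Measuring the contact set of an obstacle problem or of a concave envelope is central to the stochastic homogenisation of fully nonlinear equations by Caffarelli, Souganidis \& Wang \cite{csw} and Armstrong \& Smart \cite{as}. In that setting the environment does not depend on the height of the solution, so the counting problem described above does not arise. We use the discrete form of the Aleksandrov estimate, as in Kuo \& Trudinger \cite{kt}, and the method of sliding paraboloids, as in Savin \cite{savin}.

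\subsection{Main Contributions and Structure of the Paper}

Our main contribution is to show that the thresholds defined by extremal dynamics, by constant force, and by slow driving all agree, without any restriction on the dimension and without any perturbative assumption.

Section \ref{sec:surfaces} collects the monotonicity and symmetry properties of surfaces. In Section \ref{sec:pinned}, we construct stable surfaces for $f > f_*$ and deduce that $f_* = f_c$. In Section \ref{sec:moving}, we rule out stable surfaces for $f < f_c$. Section \ref{sec:extremal} turns to the dynamics \eqref{eq:model} and proves Theorem \ref{thm:main}. Part \ref{it:above} needs a further argument, since crossing a stable surface on the whole torus accounts for only one time with $M_t \leq f$, whereas we need a positive fraction of all times. Finally, Section \ref{sec:sandpiles} contains the proofs of Theorems \ref{thm:closed} and \ref{thm:open}. The classical estimates that we quote are stated in Appendix \ref{sec:appendix}.

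\section{Stable Surfaces} \label{sec:surfaces}

All comparison arguments below rest on the following observation:
\begin{equation} \label{eq:touch}
    \text{if $w(x) = v(x)$ and $w \leq v$ at the neighbours of $x$, then } \Delta w(x) \leq \Delta v(x).
\end{equation}
We also use that each $S_x$ is locally finite with gaps of length at most one, and that $\Delta \lvert x\rvert^2 = 1$, where $\lvert \cdot\rvert$ is the Euclidean norm.

\begin{lemma} \label{lem:least}
Let $f \geq 0$ and let $V$ be $\Z^d$, $\T$, or a cube.
\begin{enumerate}[noitemsep, label = (\roman*)]
    \item \label{it:nopass} Let $u \leq v$ be surfaces on $V$, with $v$ being $f$-stable. Toppling an interior site $x$ of $u$ with $\Delta u(x) > f$ preserves the inequality $u \leq v$.
    \item \label{it:least} If there is a nonnegative $f$-stable surface on $V$, then there is a least one. It satisfies $\Delta u \geq -1$ in the interior of $V$.
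    \item \label{it:cube} For $V = Q_L$, this least surface exists. It is at most $dL^2 + 1$ everywhere and at most $1$ on the boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
In \ref{it:nopass}, we have $u(x) < v(x)$ by \eqref{eq:touch}, so the next point of $S_x$ is at most $v(x)$.

For \ref{it:least}, let $u$ be the pointwise infimum of all nonnegative $f$-stable surfaces. At each site the infimum is attained, so $u$ is a surface, and it is $f$-stable by \eqref{eq:touch}. If $u(x) \leq 1$, then $\Delta u(x) \geq -1$ because $u \geq 0$. If $u(x) > 1$, lower $u(x)$ to the preceding point of $S_x$. The result is nonnegative, and the stress has not increased at any other site. By minimality, the stress at $x$ now exceeds $f$. Hence $\Delta u(x) + 1 > f \geq 0$.

For \ref{it:cube}, round the function $dL^2 - \lvert x\rvert^2$ up to the medium. This gives a nonnegative $0$-stable surface bounded by $dL^2 + 1$. Lowering a boundary value does not affect stability, which gives the last claim.
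\end{proof}

By \ref{it:nopass}, a sequence of topplings at stresses above $f$ that starts from the flat surface stays below every nonnegative $f$-stable surface. If it ends at an $f$-stable surface, it therefore ends at the least one. Moreover, in the parallel dynamics on $\Z^d$, a site that topples infinitely often forces its neighbours to do the same. This justifies the assertions made before Definition \ref{def:fc} and Theorem \ref{thm:closed}.

\begin{lemma} \label{lem:tilt}
For every deterministic function $\psi$, the medium $(S_x - \psi(x))_x$ has the same law as $S$. In particular, if $\alpha \leq \Delta \psi \leq \beta$ in the interior of $z + Q_{\ell}$, then the probability that there is an $f$-stable surface $v$ on $z + Q_{\ell}$ with $\lvert v - \psi\rvert \leq \eps \ell^2$ lies between $p(f - \beta, \eps, \ell)$ and $p(f - \alpha, \eps, \ell)$.
\end{lemma}

\begin{proof}
The sets $S_x$ are independent and each is stationary. The second claim follows by regarding $v - \psi$ as a surface in the shifted medium.
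\end{proof}

\section{The Pinned Phase} \label{sec:pinned}

In this section we show that stable surfaces are abundant when $f > f_*$. We first work in a cube, and then patch cubes together to obtain surfaces on $\Z^d$ and on $\T$.

\subsection{Exponential Bound in a Cube}

\begin{proposition} \label{prop:pinned}
For $f > f_*$ and $\eps > 0$, we have $p(f, \eps, L) \geq 1 - C e^{-c L^d}$ for all $L \geq 1$.
\end{proposition}

\begin{proof}
We may assume that $\eps \leq 1$. Fix $\delta \in (0, 1)$ with $f - \delta > f_*$ and put $\theta = \delta/5$. An integer $\ell$ will be chosen at the end, independently of $L$, and we may take $L$ large compared with $\ell$. Let $u$ be the least nonnegative $f$-stable surface on $Q_L$. It suffices to bound the probability that $\max u > \eps L^2$, so suppose that this event occurs.

\textit{The contact set:} Let $P = [-\frac{\eps L}{8d}, \frac{\eps L}{8d}]^d$, so that $\lvert \xi \cdot y\rvert \leq \eps L^2/8$ for $\xi \in P$ and $y \in [-L, L]^d$. Let $\Gamma$ be the set of sites that maximise $u(x) - \xi \cdot x$ over $Q_L$ for some $\xi \in P$. Every $x \in \Gamma$ has $u(x) \geq \frac{3}{4} \eps L^2$, and so it is an interior site by Lemma \ref{lem:least} \ref{it:cube}. If $x$ is a maximiser for $\xi$, then
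\[
    u(x + e_i) - u(x) \leq \xi_i \leq u(x) - u(x - e_i), \qquad i = 1, \dots, d.
\]
The lengths of these $d$ intervals add up to $-2d \Delta u(x) \leq 2d$, so their product is at most $2^d$. The corresponding boxes cover $P$. Therefore
\begin{equation} \label{eq:contact}
    \lvert \Gamma\rvert \geq \Bigl(\frac{\eps L}{8d}\Bigr)^d.
\end{equation}
For $y \in [-L, L]^d$, define
\[
    g(y) = \min_{\xi \in P} \Bigl(\xi \cdot y + \max_{x \in Q_L} \bigl(u(x) - \xi \cdot x\bigr)\Bigr).
\]
This function is concave and $L$-Lipschitz, and $\lvert g\rvert \leq (d + 2) L^2$. We have $g \geq u$ on $Q_L$, with equality on $\Gamma$.

\textit{Discretisation of the envelope:} Apply Theorem \ref{thm:bronshtein} after rescaling. It provides a deterministic family $\mathcal{G}$ of concave functions on $[-L, L]^d$, with
\[
    \log \lvert \mathcal{G}\rvert \leq C_1 (L/\ell)^d,
\]
such that every possible $g$ is within $\theta \ell^2$ of some $\tilde{g} \in \mathcal{G}$. The constant $C_1$ depends only on $d$ and $\theta$. Given $\tilde{g} \in \mathcal{G}$ and a site $x$ with $x + Q_{\ell} \subset Q_L$, call $x$ \emph{bad for} $\tilde{g}$ if there is no $f$-stable surface on $x + Q_{\ell}$ within $\theta \ell^2$ of
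\[
    \psi(y) = \tilde{g}(y) + \delta \lvert y - x\rvert^2 - \tfrac{1}{2} \delta \ell^2.
\]
By concavity, $\Delta \psi \leq \delta$. By Lemma \ref{lem:tilt}, $x$ is thus bad for $\tilde{g}$ with probability at most $q = 1 - p(f - \delta, \theta, \ell)$.

\textit{Contact sites are bad:} Let $\tilde{g} \in \mathcal{G}$ be within $\theta \ell^2$ of $g$, and let $x \in \Gamma$ satisfy $x + Q_{\ell} \subset Q_L$. Suppose that $x$ is not bad for $\tilde{g}$, and let $v$ be a surface that shows this. Then
\[
    v \geq g + \bigl(\tfrac{\delta}{2} - 2\theta\bigr) \ell^2 > u \quad \text{on the boundary of } x + Q_{\ell},
\]
while
\[
    v(x) \leq g(x) - \bigl(\tfrac{\delta}{2} - 2\theta\bigr) \ell^2 < u(x).
\]
Furthermore, $v \geq \frac{3}{4} \eps L^2 - d L \ell - \ell^2 \geq 0$ for large $L$. Replace $u$ by $\min(u, v)$ on $x + Q_{\ell}$. The new surface is nonnegative, and it is $f$-stable by \eqref{eq:touch}, because it differs from $u$ only in the interior of $x + Q_{\ell}$. This contradicts the minimality of $u$. Hence $x$ is bad for $\tilde{g}$.

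\textit{The union bound:} For large $L$, at least half of the sites counted in \eqref{eq:contact} satisfy $x + Q_{\ell} \subset Q_L$. Split $Q_L$ into residue classes modulo $2\ell + 1$. Each class has at most $(2L/\ell)^d$ sites, and one of them contains at least $c_1 (L/\ell)^d$ sites that are bad for $\tilde{g}$, where $c_1 = \frac{1}{2} (\frac{\eps}{24 d})^d$. For fixed $\tilde{g}$, the sites of one class are bad independently, since their cubes are disjoint. Consequently,
\[
    \pr(\max u > \eps L^2) \leq (2\ell + 1)^d \Bigl(e^{C_1} \, 2^{2^d} q^{c_1}\Bigr)^{(L/\ell)^d}.
\]
Neither $C_1$ nor $c_1$ depends on $\ell$. Since $f - \delta > f_*$, we can choose $\ell$ so that the expression in the large brackets is at most $1/2$.
\end{proof}

\subsection{Surfaces on the Lattice and on the Torus}

\begin{proposition} \label{prop:global}
Let $f > f_*$. Then $u^f$ exists almost surely and satisfies \eqref{eq:tail}. Moreover, with probability tending to one as $L \to \infty$, there is a nonnegative $f$-stable surface $u$ on $\T$ with $\sum_x u(x) \leq C N$.
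\end{proposition}

\begin{proof}
Fix $\delta \in (0, 1)$ with $f - \delta > f_*$ and put $\theta = \delta/32$. The letters $R$ and $R'$ range over $\{1, 2, 4, \dots\}$. A \emph{bowl} with centre $z$ and radius $R$ is an $f$-stable surface on $z + Q_R$ within $\theta R^2$ of the function
\[
    y \mapsto \theta R^2 + \delta \sum_{i = 1}^d \bigl(\lvert y_i - z_i\rvert - R/2\bigr)_+^2.
\]
The Laplacian of this function is at most $\delta$. By Lemma \ref{lem:tilt} and Proposition \ref{prop:pinned}, the event $F(z, R)$ that there is no such bowl has probability at most $C e^{-c R^d}$. A bowl is nonnegative, is at most $2\theta R^2$ where $\lvert y - z\rvert_{\infty} \leq R/2$, and is at least $8 \theta R^2$ on its boundary. In particular, on the boundary of $z + Q_R$, a bowl of radius $2R$ lies weakly below a bowl of radius $R$ with the same centre.

On $\Z^d$, suppose that there are bowls with centre $z$ and all radii $R' \geq R$. At each site, take the minimum over the bowls defined there. This minimum is attained by a bowl that has the site in its interior. By \eqref{eq:touch}, we obtain a nonnegative $f$-stable surface on $\Z^d$, so $u^f(z) \leq 2\theta R^2$. The supposition fails with probability at most $\sum_{R' \geq R} \pr(F(z, R')) \leq C e^{-c R^d}$. This proves the first claim.

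On $\T$, let $R_L$ be the largest radius with $2R_L < L$. With probability tending to one, there is a bowl of radius $R_L$ around every site. On this event, fix $z$, and let $R \leq R_L$ be minimal such that none of the events $F(z, R')$ with $R \leq R' \leq R_L$ occurs. Take the minimum of the bowls of radius $R_L$ around all sites and of the bowls with centre $z$ and radii between $R$ and $R_L$. At a boundary site of a bowl of radius $R_L$, the bowl centred at that site is lower. So, as before, the minimum is $f$-stable. The least nonnegative $f$-stable surface $u$ on $\T$ therefore exists and satisfies
\[
    \frac{1}{N} \sum_{z \in \T} u(z) \leq 1 + \sum_{R < R_L} R^2 Y_R, \qquad Y_R = \frac{1}{N} \sum_{z \in \T} \one_{F(z, R)}.
\]
Events attached to disjoint cubes are independent, so $\operatorname{Var}(Y_R) \leq C R^d e^{-c R^d}/N$. The right-hand side above has bounded mean and standard deviation at most $C N^{-1/2}$. Chebyshev's inequality gives the second claim.
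\end{proof}

\begin{proposition} \label{prop:equal}
We have $f_c = f_*$. In particular, $f_c \leq 1$.
\end{proposition}

\begin{proof}
Proposition \ref{prop:global} shows that $f_c \leq f_*$. Conversely, let $f > f_c$. The existence of a nonnegative $f$-stable surface on $\Z^d$ is a translation invariant event, so it has probability one. The least such surface $u = u^f$ has a translation invariant law and satisfies $\lvert \Delta u\rvert \leq 1 + f$.

Fix $\eps > 0$. By Lemma \ref{lem:harnack}, there is $\eta \in (0, 1)$ with the following property for all large $\ell$: if $u(x) > \eps \ell^2$, then $u(y) > \eta \ell^2$ whenever $\lvert y - x\rvert \leq \eta \ell$. Hence, if $\max_{Q_{\ell}} u > \eps \ell^2$, then $u > \eta \ell^2$ on a fixed positive fraction of $Q_{2\ell}$. By Markov's inequality,
\[
    1 - p(f, \eps, \ell) \leq \pr\Bigl(\max_{Q_{\ell}} u > \eps \ell^2\Bigr) \leq C \, \pr\bigl(u(0) > \eta \ell^2\bigr) \to 0
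\]
as $\ell \to \infty$. Thus $f \geq f_*$.
\end{proof}

\section{The Moving Phase} \label{sec:moving}

We now show that stable surfaces are exponentially unlikely below the threshold. To cover the open system as well, we allow the surface to occupy only part of the torus. We write $\bar{u} = \frac{1}{N} \sum_x u(x)$ and $\lVert u\rVert^2 = \frac{1}{N} \sum_x u(x)^2$.

\begin{proposition} \label{prop:moving}
Let $0 \leq f < f_c$. Let $A$ be either $\T$ or a cube in $\T$ of side at least $L/3$, and let $a \in \R$. With probability at least $1 - C e^{-c L^d}$, there is no function $u \colon \T \to \R$ such that
\begin{gather}
    \lvert \Delta u\rvert \leq 1 \text{ on } \T, \qquad \bar{u} \in [a, a + 1], \qquad \sum_{x \in A} \Delta u(x) \geq 0, \label{eq:class} \\
    u(x) \in S_x \text{ and } \Delta u(x) \leq f \quad \text{for all } x \in A. \label{eq:onmedium}
\end{gather}
The constants do not depend on $A$ or $a$.
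\end{proposition}

\begin{proof}
Fix $\delta \in (0, 1)$ with $f + \delta < f_c = f_*$. By Definition \ref{def:fstar} and monotonicity in $\eps$, there are $\eps \in (0, 1)$ and an integer $\ell_0$ such that
\begin{equation} \label{eq:fails}
    p(f + \delta, \eps, \ell) \leq 1 - \eps \qquad \text{for all } \ell \geq \ell_0.
\end{equation}
Let $K$ be a large integer, to be chosen later, and consider the $K^6$ scales $\ell = 2^j K \ell_0$, $1 \leq j \leq K^6$. Until the final step, constants do not depend on $K$ or $\ell$, and $L$ is large compared with all these scales. Let $\mathcal{U}$ be the deterministic set of functions satisfying \eqref{eq:class}. With $P_s = e^{s\Delta}$ denoting the heat semigroup, define the smoothing operators
\[
    \Pi_{\ell} = 2 P_s - P_{2s} = I - (I - P_s)^2, \qquad s = (K \ell)^2.
\]

\textit{Choice of scale:} The eigenvalues of $-\Delta$ are
\[
    \lambda_k = \frac{1}{d} \sum_{i = 1}^d \Bigl(1 - \cos \frac{2\pi k_i}{L}\Bigr) \geq \frac{c \lvert k\rvert^2}{L^2}, \qquad k \in \Z^d \cap (-L/2, L/2]^d.
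\]
Let $u \in \mathcal{U}$ and let $b_k$ be the coefficients of $\Delta u$ in a real eigenbasis that is orthonormal for $\lVert \cdot\rVert$. Then $\sum_k b_k^2 \leq 1$ and
\[
    \frac{\lVert u - \Pi_{\ell} u\rVert^2}{s^2} = \sum_{k \neq 0} b_k^2 \frac{(1 - e^{-s\lambda_k})^4}{(s \lambda_k)^2} \leq \sum_{k \neq 0} b_k^2 \min\Bigl(s\lambda_k, \frac{1}{s\lambda_k}\Bigr)^2.
\]
From one scale to the next, $s$ is multiplied by four. Hence the sum of the right-hand side over all scales is at most $3$. At one of the scales, which depends on $u$, we therefore have
\begin{equation} \label{eq:goodscale}
    \lVert u - \Pi_{\ell} u\rVert \leq \frac{2s}{K^3} = \frac{2\ell^2}{K}.
\end{equation}

\textit{Entropy of the smoothed functions:} Fix a scale $\ell$ and put $\varrho = \ell^2/K \geq 1$. Let $\mathcal{N}_{\ell}$ be a maximal $\varrho$-separated subset of $\Pi_{\ell} \mathcal{U}$ for the norm $\lVert \cdot\rVert$. The mean of an element of $\Pi_{\ell} \mathcal{U}$ lies in $[a, a + 1]$. Its other coefficients lie in the ellipsoid with semi-axes
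\[
    \alpha_k = \frac{2 e^{-s\lambda_k}}{\lambda_k} = 2 \varrho K^3 \, \frac{e^{-s\lambda_k}}{s\lambda_k}.
\]
The coordinates with $\alpha_k \leq \varrho/8$ contribute at most $\varrho/8$ to the norm. By comparing volumes, the ellipsoid in the remaining coordinates can be covered by $\prod (24 \alpha_k/\varrho)$ balls of radius $\varrho/8$, and $[a, a + 1]$ can be covered by eight such balls. This covers $\Pi_{\ell} \mathcal{U}$ by balls of radius $3\varrho/8$, each of which contains at most one point of $\mathcal{N}_{\ell}$. Comparing the sum with an integral, we get
\begin{equation} \label{eq:entropy}
\begin{split}
    \log \lvert \mathcal{N}_{\ell}\rvert &\leq 3 + \sum_{k \neq 0} \log_+ \frac{24 \alpha_k}{\varrho} \leq 3 + C \Bigl(\frac{L}{\sqrt{s}}\Bigr)^d \int_{\R^d} \log_+ \frac{C K^3 e^{-c\lvert \xi\rvert^2}}{\lvert \xi\rvert^2} \, \mathrm{d} \xi \\
    &\leq 3 + C \, \frac{(\log K)^{1 + d/2}}{K^d} \Bigl(\frac{L}{\ell}\Bigr)^d.
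\end{split}
\end{equation}

\textit{A fixed profile fails in many cubes:} Place a grid of $n$ disjoint translates of $Q_{\ell}$ in $A$, leaving at most $C \ell L^{d - 1}$ sites uncovered. Then $n$ is comparable to $(L/\ell)^d$. Fix $\psi \in \mathcal{N}_{\ell}$, say $\psi = \Pi_{\ell} u'$ with $u' \in \mathcal{U}$, so that $\Delta \psi = \Pi_{\ell} \Delta u'$. We have $\lvert \Delta \psi\rvert \leq 3$. By Lemma \ref{lem:heat}, the oscillation of $\Delta \psi$ over a cube of the grid is at most $C\ell/\sqrt{s} = C/K$, which is below $\delta/2$ for large $K$. By the same lemma and the symmetry of $\Pi_{\ell}$,
\[
    \sum_{x \in A} \Delta \psi(x) \geq \sum_{x \in A} \Delta u'(x) - \sum_{x \in \T} \bigl\lvert \Pi_{\ell} \one_A(x) - \one_A(x)\bigr\rvert \geq -C K \ell L^{d - 1}.
\]
On each cube, either $\Delta \psi \geq -\delta$ throughout or $\Delta \psi \leq -\delta/2$ throughout. For large $L$, the last display forces at least $\delta n/8$ cubes to be of the first kind.

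Say that $\psi$ \emph{fails} in a cube if the cube carries no $f$-stable surface within $\eps \ell^2$ of $\psi$. By Lemma \ref{lem:tilt} and \eqref{eq:fails}, $\psi$ fails in each cube of the first kind with probability at least $\eps$, and these events are independent. The Chernoff bound gives
\begin{equation} \label{eq:chernoff}
    \pr\bigl(\psi \text{ fails in fewer than } \eps \delta n/16 \text{ cubes}\bigr) \leq e^{-\eps \delta n/64}.
\end{equation}

\textit{A stable surface yields a profile that rarely fails:} Suppose that $u$ satisfies \eqref{eq:class} and \eqref{eq:onmedium}. Choose $\ell$ as in \eqref{eq:goodscale} and $\psi \in \mathcal{N}_{\ell}$ with $\lVert \psi - \Pi_{\ell} u\rVert \leq \varrho$. The difference $w = u - \psi$ satisfies $\lVert w\rVert \leq 3\ell^2/K$ and $\lvert \Delta w\rvert \leq 4$. With $r = \eps \ell^2/8$, it follows that $\lvert w - P_r w\rvert \leq 4r = \eps \ell^2/2$ everywhere. The restriction of $u$ to any cube $Q$ of the grid is an $f$-stable surface. So if $\psi$ fails in $Q$, then $\max_Q \lvert w\rvert > \eps \ell^2$, and hence $\max_Q \lvert P_r w\rvert > \eps \ell^2/2$. By Jensen's inequality and Lemma \ref{lem:heat}, the number of such cubes is at most
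\begin{equation} \label{eq:fewfail}
    \frac{4}{\eps^2 \ell^4} \sum_Q \max_Q P_r(w^2) \leq \frac{C}{\ell^{4 + d}} \sum_{y \in \T} w(y)^2 \leq \frac{C n}{K^2}.
\end{equation}

\textit{Conclusion:} Choose $K$ so large that the bound in \eqref{eq:fewfail} is less than $\eps \delta n/16$ and the bound in \eqref{eq:entropy} is at most $3 + \eps \delta n/128$. If a function $u$ as in the statement exists, then the event in \eqref{eq:chernoff} occurs for some scale $\ell$ and some $\psi \in \mathcal{N}_{\ell}$. This has probability at most $\sum_{\ell} e^{3 - \eps \delta n/128}$. The finitely many scales do not depend on $L$, so this sum is at most $C e^{-c L^d}$.
\end{proof}

\section{The Extremal Dynamics} \label{sec:extremal}

This section proves Theorem \ref{thm:main} and Proposition \ref{prop:bounds}. We begin by realising \eqref{eq:model} as a moving surface.

Let $h_0$ be a deterministic stress field with sum zero, and let $u_0$ solve $\Delta u_0 = h_0$ and $\bar{u}_0 = 0$. Let $S'_x$, $x \in \T$, be independent one-sided renewal processes with first points $u_0(x)$ and gaps distributed as $U$. We obtain $u_{t + 1}$ from $u_t$ by advancing the site $x_t$ that maximises $\Delta u_t$ to the next point of $S'_{x_t}$, and we call this \emph{step} $t$. Then $h_t = \Delta u_t$ follows \eqref{eq:model}, where $U_t$ is the gap used in step $t$, and
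\begin{equation} \label{eq:meanheight}
    N \bar{u}_t = U_0 + \dots + U_{t - 1}.
\end{equation}
Given the evolution up to a finite stopping time, the unused gaps are independent copies of $U$.

A site loses stress only by toppling, and it topples at stress $M_t \geq 0$. Hence its stress is at least $-1$ at all times after its first toppling, and at least its initial value before that. Since the total stress is zero, $h_t$ remains in a bounded set, and so does $u_t - \bar{u}_t$. By \eqref{eq:meanheight}, it follows that $\min_x u_t(x) \to \infty$ almost surely.

We shall estimate the time averages
\[
    F_T(f) = \frac{1}{T} \, \ev\bigl[\#\{t < T \colon M_t \leq f\}\bigr].
\]
Integrating $F_T(f)$ over $h_0$ against a stationary distribution $\pi_L$ gives $\pi_L(M \leq f)$. Since $0 \leq F_T \leq 1$, Fatou's lemma shows that an upper bound on $\limsup_T F_T(f)$, or a lower bound on $\liminf_T F_T(f)$, carries over to $\pi_L(M \leq f)$ if it holds for every $h_0$.

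\subsection{Stationary Distributions and the Signal Below the Threshold}

\begin{lemma} \label{lem:stationary}
A stationary distribution exists. Every stationary distribution $\pi_L$ satisfies $\pi_L(M \in I) \leq (4d^2 + 1) \rho \lvert I\rvert$ for all intervals $I$.
\end{lemma}

\begin{proof}
Each step changes $2d + 1$ stresses. Given the past, the new stress of the toppled site lies in $I$ with probability at most $\rho \lvert I\rvert$, and that of each neighbour with probability at most $2d \rho \lvert I\rvert$. If $M_t \in I$, then the value $h_t(x_t)$ is either an initial value or was produced by such a change, and it is destroyed in step $t$. Thus the expected number of $t < T$ with $M_t \in I$ is at most $N + (4d^2 + 1) \rho \lvert I\rvert T$. This proves the second claim.

The averages $\frac{1}{T} \sum_{t < T} \pr(h_t \in \cdot)$ are supported in a fixed compact set, so they have a weak limit point $\pi$. The transition kernel is weakly continuous at every field with a unique maximiser. By the Krylov--Bogolyubov argument, $\pi$ is stationary provided that it gives no mass to ties for the maximum. Fix $x \neq y$. Any step that changes $h(x) - h(y)$ changes it by $\kappa U_t$, where $\kappa$ is determined by the past and $\lvert \kappa\rvert \geq \frac{1}{2d}$, and a toppling of $x$ is such a step. As above, the expected number of $t < T$ with $x_t = x$ and $\lvert h_t(x) - h_t(y)\rvert < \eps$ is at most $1 + 4d\rho \eps T$. The open set of fields whose two largest stresses differ by less than $\eps$ therefore has $\pi$-measure at most $4d\rho N^2 \eps$. Letting $\eps \to 0$ completes the proof.
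\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} \ref{it:below} and \ref{it:edge}]
Since $M \geq 0$, we may assume in \ref{it:below} that $0 \leq f < f_c \leq 1$. Applying Lemma \ref{lem:coupling} at each site, we couple $S'$ with a stationary medium $S$ so that the two agree above some finite height. After an almost surely finite time, $u_t$ is then a surface in $S$ and $\Delta u_t \geq -1$.

Let $E_a$ be the event that some function satisfies \eqref{eq:class} and \eqref{eq:onmedium} with $A = \T$, and let $Z_a$ be the number of times $t$ with $\bar{u}_t \in [a, a + 1)$. By \eqref{eq:meanheight}, $Z_a$ counts the points of a renewal process in an interval of length $N$, so $\ev[Z_a^2] \leq C N^2$. After the initial period, $M_t \leq f$ and $\bar{u}_t \in [a, a + 1)$ together imply $E_a$. By dominated convergence, the initial period does not contribute to $\limsup_T F_T(f)$. Since $0 \leq \bar{u}_t \leq t$, the Cauchy--Schwarz inequality and Proposition \ref{prop:moving} give
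\[
    \limsup_{T \to \infty} F_T(f) \leq \limsup_{T \to \infty} \frac{1}{T} \sum_{a = 0}^{T} \ev[\one_{E_a} Z_a] \leq C N e^{-c N}.
\]
This proves \ref{it:below}. For \ref{it:edge}, take $f' < f_c$, apply \ref{it:below} at level $f'$ and Lemma \ref{lem:stationary} with $I = (f', f]$, and let $f' \uparrow f_c$.
\end{proof}

\subsection{The Signal Above the Threshold}

The idea of the next proof is to place a fixed family of paraboloids in the way of the surface. In $T$ steps, the surface crosses a number of them that is at least of order $T$. Near a typical crossing point, there is a small stable surface that has to be crossed first, and this requires a step with $M_t \leq f$. It remains to show that each step is used in this way by only a bounded number of paraboloids.

\begin{proof}[Proof of Theorem \ref{thm:main} \ref{it:above}]
Fix $\delta \in (0, \frac{1}{4}]$ with $f - 2\delta > f_c$. Let $\ell \geq 2$ be an integer, to be chosen later, and let $L > 2\ell$. Constants in this proof depend neither on $\ell$ nor on $h_0$. Fix an integer $a_0 > \max u_0 + \ell^2$. A \emph{paraboloid} is a function on $\T$ of the form
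\[
    \psi(y) = a + \delta \operatorname{dist}(y, z)^2, \qquad z \in \T, \quad a \in \{a_0, a_0 + 1, \dots\},
\]
where $\operatorname{dist}$ is the Euclidean distance on the torus. Lifted to $\Z^d$, it is a minimum of functions with Laplacian $\delta$, so $\Delta \psi \leq \delta$ by \eqref{eq:touch}. We say that step $t$ is \emph{close to} $\psi$ if
\[
    u_t \leq \psi \text{ on } \T \qquad \text{and} \qquad u_t(x_t) \geq \psi(x_t) - \ell^2.
\]
The \emph{crossing step} of $\psi$ is the first $t$ for which $u_{t + 1} \leq \psi$ fails. This step is close to $\psi$, because gaps have length at most one.

\textit{A step is close to few paraboloids:} Fix $t$, write $y = x_t$, and set $D_i^{\pm} = u_t(y \pm e_i) - u_t(y)$. Suppose that step $t$ is close to the paraboloid with parameters $(z, a)$, and let $w \in \Z^d$ be a shortest representative of $y - z$. Then $\psi(y \pm e_i) \leq \psi(y) + \delta (1 \pm 2 w_i)$, which gives
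\[
    D_i^+ - \ell^2 - \delta \leq 2\delta w_i \leq \ell^2 + \delta - D_i^-, \qquad i = 1, \dots, d.
\]
These intervals do not depend on $(z, a)$. They are nonempty, and their lengths add up to $2d(\ell^2 + \delta - M_t) \leq 2d(\ell^2 + \delta)$. So there are at most $C \ell^{2d}$ possibilities for $z$, and for each of them at most $\ell^2 + 1$ possibilities for $a$. Each step is therefore close to at most
\[
    J = C \ell^{2d + 2}
\]
paraboloids.

\textit{Shields:} A \emph{shield} for a pair $(\psi, x)$ is an $f$-stable surface $v$ on $x + Q_{\ell}$, in the medium $S'$, that lies within $\frac{1}{2} \delta \ell^2$ of
\[
    y \mapsto \psi(y) + \delta \lvert y - x\rvert^2 - \tfrac{1}{2} \delta \ell^2.
\]
It satisfies $v(x) \leq \psi(x)$, as well as $v \geq \psi$ on the boundary and $v \geq \psi - \ell^2/4$ on the whole cube.

Let $t$ be the crossing step of $\psi$, put $x = x_t$, and suppose that $(\psi, x)$ has a shield $v$. On $x + Q_{\ell}$ we have $u_0 \leq v$, while $u_{t + 1}(x) > \psi(x) \geq v(x)$. Let $s \leq t$ be the first step that takes the surface strictly above $v$ at a site of the cube, and call this site $y$. Then $u_s \leq v$ on the cube, and $u_s(y) = v(y)$ because $v(y) \in S'_y$. If $y$ were on the boundary, step $s$ would cross $\psi$ at a site other than $x$, which is impossible. So $y$ is an interior site, and \eqref{eq:touch} yields
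\[
    M_s = \Delta u_s(y) \leq \Delta v(y) \leq f.
\]
Moreover, step $s$ is close to $\psi$, since $u_s \leq \psi$ and $u_s(y) = v(y) \geq \psi(y) - \ell^2$.

Let $X_T$ be the number of paraboloids whose crossing step $t$ is less than $T$, and let $Y_T$ be the number of those for which $(\psi, x_t)$ has no shield. We have shown that
\begin{equation} \label{eq:charge}
    X_T - Y_T \leq J \cdot \#\{s < T \colon M_s \leq f\}.
\end{equation}

\textit{Shields are rarely missing:} The crossing site depends on the medium, so we argue at an earlier time, when the relevant part of the medium is still unexplored. Fix $(\psi, x)$, and let $\sigma = \sigma(\psi, x)$ be the first step that is close to $\psi$ and topples a site of $x + Q_{\ell}$, with $\sigma = \infty$ if there is none. This is a stopping time for $(u_t)_{t \geq 0}$. On $\{\sigma < \infty\}$, all earlier topplings in the cube started below $\psi - \ell^2$, and so did the initial surface. Hence
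\[
    u_{\sigma} \leq \psi - \ell^2 + 1 \leq \psi - \tfrac{3}{4} \ell^2 \qquad \text{on } x + Q_{\ell}.
\]
The existence of a shield depends only on the points of the medium at or above $\psi - \ell^2/4$. Conditionally on $u_0, \dots, u_{\sigma}$, Lemma \ref{lem:coupling} lets us replace these points by those of a stationary medium, except with probability $C \ell^d e^{-c\ell^2}$. The profile in the definition of a shield has Laplacian at most $2\delta$. By Lemma \ref{lem:tilt} and Proposition \ref{prop:pinned}, the conditional probability that $(\psi, x)$ has no shield is at most
\[
    q = 1 - p(f - 2\delta, \delta/2, \ell) + C \ell^d e^{-c\ell^2} \leq C e^{-c\ell}.
\]
If $\psi$ is crossed at $x$ before time $T$, then $\sigma(\psi, x) < T$. Each step equals $\sigma(\psi, x)$ for at most $J \lvert Q_{\ell}\rvert$ pairs. Therefore
\begin{equation} \label{eq:missing}
    \ev[Y_T] \leq q \sum_{\psi, x} \pr\bigl(\sigma(\psi, x) < T\bigr) \leq q J \lvert Q_{\ell}\rvert T.
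\end{equation}

\textit{Conclusion:} The paraboloid with parameters $(z, a)$ is crossed before time $T$ whenever $a < u_T(z)$. By \eqref{eq:meanheight},
\[
    \ev[X_T] \geq \sum_{z \in \T} \ev[u_T(z) - a_0] = T \, \ev[U] - N a_0.
\]
Now $q$ decays exponentially in $\ell$, whereas $J \lvert Q_{\ell}\rvert$ grows polynomially. We may thus fix $\ell$, independently of $L$ and $h_0$, with $q J \lvert Q_{\ell}\rvert \leq \ev[U]/2$. Then \eqref{eq:charge} and \eqref{eq:missing} give
\[
    \liminf_{T \to \infty} F_T(f) \geq \frac{\ev[U]}{2J}
\]
for every $L > 2\ell$ and every $h_0$.
\end{proof}

\subsection{Bounds on the Threshold}

\begin{proof}[Proof of Proposition \ref{prop:bounds}]
The energy $-\frac{1}{2} \sum_x u_t(x) \Delta u_t(x)$ is nonnegative, and step $t$ changes it by $U_t^2/2 - U_t M_t$. Since $U_t$ is independent of $M_t$,
\[
    \limsup_{T \to \infty} \frac{1}{T} \sum_{t < T} \ev[M_t] \leq \frac{\ev[U^2]}{2\ev[U]}.
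\]
For $0 \leq f < f_c$, the proof of Theorem \ref{thm:main} \ref{it:below} shows that the left-hand side is at least $f (1 - C e^{-cN})$. This gives the upper bound.

For the lower bound, let $f > f_c$. By Proposition \ref{prop:global}, with probability tending to one there is an $f$-stable surface on $\T$ with $\bar{u} \in [0, C]$. The sets $S_x$ are independent and have intensity $1/\ev[U]$. So the expected number of such surfaces is $\ev[U]^{-N}$ times the volume of $\{u \in \R^{\T} \colon \bar{u} \in [0, C], \, \Delta u \leq f\}$. The simplex $\{h \leq f, \, \sum_x h(x) = 0\}$ has $(N - 1)$-dimensional volume $\sqrt{N} (fN)^{N - 1}/(N - 1)!$, so this expected number equals
\[
    \frac{C N (fN)^{N - 1}}{\ev[U]^N (N - 1)! \prod_{k \neq 0} \lambda_k}.
\]
If no coordinate of $k$ vanishes, then $\lambda_k$ is at least the geometric mean of the numbers $1 - \cos(2\pi k_i/L)$. The $O(L^{d - 1})$ other nonzero eigenvalues are at least $c L^{-2}$. As $\prod_{j = 1}^{L - 1} (1 - \cos(2\pi j/L)) = L^2 2^{1 - L}$, we obtain $\prod_{k \neq 0} \lambda_k \geq 2^{-N} e^{-o(N)}$. The expected number is thus at most $(2ef/\ev[U])^N e^{o(N)}$. It cannot tend to zero, so $f \geq \ev[U]/(2e)$.
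\end{proof}

\section{Closed and Open Sandpiles} \label{sec:sandpiles}

It remains to deduce the results on sandpiles from Sections \ref{sec:pinned} and \ref{sec:moving}.

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Let $u_t$ be the surface after $t$ steps of the Zaitsev model, run in the medium $S$ from the flat surface $u_0$. Let $f > f_c$. The bound \eqref{eq:tail} is contained in Proposition \ref{prop:global}. By that proposition and Lemma \ref{lem:least} \ref{it:nopass}, with probability tending to one we have
\[
    U_0 + \dots + U_{t - 1} = \sum_x \bigl(u_t(x) - u_0(x)\bigr) \leq C N \qquad \text{for all } t \leq \tau_f.
\]
The law of large numbers then shows that $\pr(\tau_f \leq 2CN/\ev[U]) \to 1$.

Next, let $0 \leq f < f_c$, the case $f < 0$ being trivial. The flat surface has stress at least $-1$, and this property persists. If $\tau_f \leq T$, then $u_{\tau_f}$ therefore satisfies \eqref{eq:class} and \eqref{eq:onmedium} with $A = \T$ and some $a \in \{0, \dots, T\}$. By Proposition \ref{prop:moving}, $\pr(\tau_f \leq T) \leq C (T + 1) e^{-cN}$, and we take $T = \lceil e^{cN/2} \rceil$.
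\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
In this proof, functions on $\Lambda = Q_{L - 1}$ are extended by zero to the boundary of $Q_L$. For $f \in \R$, let $w^f$ be the least function such that $w^f(x) \in S_x$ and $\Delta w^f(x) \leq f$ for all $x \in \Lambda$. Such functions exist, by rounding a sufficiently concave function, and they are bounded from below by the maximum principle. So, as in Lemma \ref{lem:least}, there is a least one, and it satisfies $f - 1 \leq \Delta w^f \leq f$. Shifting the medium by the solution of $\Delta \psi = f$ and using Lemma \ref{lem:tilt}, we see that the law of
\begin{equation} \label{eq:mu}
    \bigl(\Delta w^f(x) - f\bigr)_{x \in \Lambda}
\end{equation}
does not depend on $f$. We define $\mu_L$ to be this law.

\textit{Convergence:} Let $g_n$ be the sum of the initial stress and the first $n$ loads, and let $\psi_n$ solve $\Delta \psi_n = -g_n$ in $\Lambda$. The Green function of $\Lambda$ is positive and the total load diverges, so $\min_{\Lambda} \psi_n \to \infty$. Let $S'_x$ be the set of partial sums of the amounts toppled at $x$, including zero. By the argument of Lemma \ref{lem:least} \ref{it:nopass}, the stress after the $n$th relaxation is $g_n + \Delta u = \Delta(u - \psi_n)$, where $u$ is the least function with $u(x) \in S'_x$ and $\Delta(u - \psi_n) \leq 0$ in $\Lambda$. Every function satisfying the last inequality lies above $\psi_n$. By Lemma \ref{lem:coupling}, we may replace $S'$ by $S$ at a cost in total variation that vanishes as $n \to \infty$. After this replacement, $u - \psi_n$ has the law of $w^0$, by Lemma \ref{lem:tilt}.

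For the concentration bound, we may assume that $0 < \eps < f_c$, by Proposition \ref{prop:bounds}.

\textit{Upper deviations:} Use \eqref{eq:mu} with $f = f_c - \eps$. If the mean stress exceeds $-f_c + \eps$, then $\sum_{\Lambda} \Delta w^f \geq 0$. Extend $w^f$ to the torus of side $4L$ by odd reflection in the faces of $Q_L$. The extension has mean zero, and its Laplacian is bounded by one in absolute value. It thus satisfies \eqref{eq:class} and \eqref{eq:onmedium} with $A = \Lambda$ and $a = 0$. By Proposition \ref{prop:moving}, this has probability at most $C e^{-cL^d}$.

\textit{Lower deviations:} Use \eqref{eq:mu} with $f = f_c + \eps/2$, and fix $\eta > 0$ with $2d\sqrt{\eta} < \eps/2$. By Proposition \ref{prop:pinned} and a vertical shift, outside an event of probability $C e^{-cL^d}$ there is an $f$-stable surface on $Q_L$ with values in $[0, \eta L^2]$. Lowering its boundary values to zero shows that $w^f \leq \eta L^2$. Let $R = \lceil \sqrt{\eta} L\rceil$, fix a face of $Q_L$, and let $r(x)$ be the distance from $x$ to this face. The function $\phi = d \, r (2R - r)$ has $\Delta \phi = -1 \leq \Delta w^f$, and it dominates $w^f$ on the boundary of the slab $\{x \in Q_L \colon r(x) \leq R\}$. By the maximum principle, $w^f \leq 2dR$ at all sites adjacent to the face. Summing over the faces, we find for large $L$ that
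\[
    \sum_{x \in \Lambda} \Delta w^f(x) = -\frac{1}{2d} \sum_{x \in \Lambda} \ \sum_{y \sim x, \, y \notin \Lambda} w^f(x) \geq -2dR \, (2L - 1)^{d - 1} \geq -\frac{\eps}{2} \lvert \Lambda\rvert.
\]
The mean of the field \eqref{eq:mu} is then at least $-f_c - \eps$.
\end{proof}

\appendix

\section{Classical Estimates} \label{sec:appendix}

We record the standard results used in the proofs. The first is due to Bronshtein \cite{bronshtein}.

\begin{theorem} \label{thm:bronshtein}
Let $\mathcal{C}$ be the class of concave functions on $[-1, 1]^d$ that are bounded by $B$ in absolute value and are $B$-Lipschitz. For $\eta \in (0, 1)$, the class $\mathcal{C}$ has an $\eta$-dense subset, in the supremum norm, with at most $\exp(C \eta^{-d/2})$ elements, where $C$ depends only on $d$ and $B$.
\end{theorem}

The next statement is the exact coupling of renewal processes with spread-out gaps that have an exponential moment. See \cite[Section VII.2]{asmussen}.

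\begin{lemma} \label{lem:coupling}
A renewal process with first point $a \in \R$ and gaps distributed as $U$ can be coupled with a stationary one so that the two agree on $[a + R, \infty)$, where $R$ is a random variable with $\pr(R > r) \leq C e^{-cr}$. The constants depend only on the law of $U$.
\end{lemma}

\begin{lemma} \label{lem:harnack}
If $u \colon \Z^d \to [0, \infty)$ satisfies $\lvert \Delta u\rvert \leq B$, then $u(x) \leq C (u(y) + B \lvert x - y\rvert^2)$ for all $x$, $y \in \Z^d$, where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
On a ball around $x$ of radius $2\lvert x - y\rvert$, the function $u$ differs by at most $C B \lvert x - y\rvert^2$ from the nonnegative harmonic function with the same boundary values. Apply the discrete Harnack inequality \cite[Section 6.3]{lawlerlimic} to the latter.
\end{proof}

\begin{lemma} \label{lem:heat}
Let $k_s(x, y)$ be the kernel of $P_s$ on $\T$. There is a constant $C$, depending only on $d$, such that the following hold for $s > 0$.
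\begin{enumerate}[noitemsep, label = (\roman*)]
    \item If $\lvert g\rvert \leq 1$ and $x \sim y$, then $\lvert P_s g(x) - P_s g(y)\rvert \leq C s^{-1/2}$.
    \item For every cube $A \subset \T$, we have $\sum_x \lvert P_s \one_A(x) - \one_A(x)\rvert \leq C s^{1/2} L^{d - 1}$.
    \item If $Q$ ranges over a grid of disjoint translates of $Q_{\ell}$, then for every $y$ we have $\sum_Q \max_{x \in Q} k_s(x, y) \leq C (\ell^{-1} + s^{-1/2})^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel is a product of one-dimensional kernels. On $\Z$, the kernel of the continuous-time simple random walk is unimodal with maximum at most $C s^{-1/2}$, so the sum of the absolute values of its increments is at most $C s^{-1/2}$. This bound is preserved by periodisation and gives (i). It also gives (iii), since the maximum over an interval is at most the average plus the variation over that interval. For (ii), the left-hand side is at most $C L^{d - 1}$ times the expected displacement of the walk at time $s$.
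\end{proof}

\end{document}
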